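\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\title[On half-space solutions of the thin obstacle problem]{On half-space solutions of the thin obstacle problem: frequencies below the half-integers and rate of blow-up}
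\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the thin obstacle problem in $\R^3$ near its planar solutions
\[
\operatorname{Re}\,(x_2+i|z|)^{\ell+1/2},\qquad \ell \text{ odd}.
\]
For every odd $\ell\ge3$ we find a homogeneous solution with frequency strictly between $\ell$ and $\ell+1/2$. In particular, $7/2$ is not the first admissible frequency above $3$ in any dimension $N\ge3$. We also prove an epiperimetric inequality, with no logarithmic loss, at all these planar solutions in $\R^3$. It gives a power rate of convergence at every point having one of them as a blow-up. Both results come from a sign property of the Weiss energy. To prove it we unfold a half-space profile into an antiperiodic trigonometric polynomial, and build the competitors at the level of this polynomial.
\end{abstract}

\maketitle

\section{Introduction}

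This paper is about the admissible homogeneities, and the convergence of blow-ups, for the \emph{thin obstacle problem}
\begin{equation}\label{top}
u\ge0\ \text{ on }\{z=0\},\qquad \Delta u\le0,\qquad \Delta u=0\ \text{ outside }\{z=0,\ u=0\}.
\end{equation}
Here $X=(x,z)\in\R^{N-1}\times\R$, and $u\in H^1_{\rm loc}$ is even in $z$. Equivalently,
\begin{equation}\label{vi}
\int_{\{z>0\}}\nabla u\cdot\nabla\varphi\ \ge0
\end{equation}
for every compactly supported $\varphi\in H^1$ such that $u+\varphi\ge0$ on $\{z=0\}$. At a contact point, the normalized rescalings of a non-trivial solution converge along subsequences to non-trivial homogeneous solutions, the \emph{blow-ups}. Their common degree is the \emph{frequency} of the point \cite{ACS}. The local theory is therefore governed by the set
\[
\cA_N:=\{\lambda>0:\ \eqref{top}\text{ has a non-trivial $\lambda$-homogeneous solution in }\R^N\}.
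\]
The set $\cA_2$ consists of the positive integers and of the numbers $\gamma=\ell+1/2$ with $\ell$ odd. The latter correspond to the \emph{planar profiles}
\begin{equation}\label{planar}
U_\gamma(X):=\operatorname{Re}\,(x_{N-1}+i|z|)^{\gamma}.
\end{equation}

By \cite{ACS,FS1}, the planar list is complete up to $3$ in every dimension: $\cA_N\cap(0,3]=\{1,3/2,2,3\}$. The next planar frequency is $7/2$. Franceschini and Savin \cite{FS2} showed that non-planar frequencies exist in $\R^3$, but their examples lie above the half-integers (see Remark \ref{rem:sym}). To our knowledge it was not known whether the gap $(3,7/2)$, or any of the gaps $(\ell,\ell+1/2)$ with $\ell\ge3$ odd, survives in dimension $N\ge3$. We show that none of them does. The same construction determines the behavior of solutions which blow up to \eqref{planar} in $\R^3$.

\begin{theorem}\label{thm:main}
Let $\ell$ be a positive odd integer and let $\gamma=\ell+1/2$.
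\begin{itemize}
\item[(i)] If $\ell\ge3$, then $\cA_N\cap(\ell,\gamma)\ne\emptyset$ for every $N\ge3$. In particular, \eqref{top} has a homogeneous solution in $\R^3$ with frequency in $(3,7/2)$.
\item[(ii)] Let $u$ solve \eqref{top} in $B_1\subset\R^3$, and suppose that one blow-up of $u$ at $0$ is a multiple of $U_\gamma$. Then, for some $a,C>0$ and some $\alpha>0$ depending only on $\ell$,
\[
|u(X)-aU_\gamma(X)|\le C|X|^{\gamma+\alpha}\qquad\text{in }B_{1/2}.
\]
\end{itemize}
\end{theorem}

\begin{remark}
Both restrictions in (i) are necessary, by the results just recalled. Thus $\cA_N\cap(\ell,\ell+1/2)$ is empty if and only if $\ell=1$ or $N=2$.
\end{remark}

\subsection{Main results in full generality}

Since $\cA_3\subset\cA_N$ for $N\ge3$, we work in $\R^3$ from now on. We fix $\ell$ and $\gamma$ as above. Let $B_r^+:=B_r\cap\{z>0\}$ and $S:=\pa B_1\cap\{z>0\}$. We identify the equator $\pa S$ with $\T=\R/2\pi\Z$ through $x=(\cos\theta,\sin\theta)$. For $\lambda\in(\ell,\ell+1)$ and $c,\psi\in H^1(S)$, set
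\[
\fa_\lambda(c,\psi):=\int_S\nabla c\cdot\nabla\psi-\lambda(\lambda+1)\,c\,\psi .
\]
The Dirichlet eigenvalues of $S$ are the numbers $j(j+1)$, $j=1,2,\dots$ Hence every $w\in H^{1/2}(\T)$ has a unique extension $E_\lambda w\in H^1(S)$ which is $\fa_\lambda$-orthogonal to $H_0^1(S)$. We define
\[
Q_\lambda(w,v):=\fa_\lambda(E_\lambda w,E_\lambda v).
\]
We write $\fa_\lambda(c)$ and $Q_\lambda(w)$ for the quadratic forms, and we drop the index when $\lambda=\gamma$. As we will see, the negative directions of $Q_\lambda$ form the space
\[
\cP:=\operatorname{span}\{\cos j\theta,\ \sin j\theta:\ j=1,3,\dots,\ell\},\qquad\dim\cP=\ell+1 .
\]
We denote by $\Pi$ the $L^2$-orthogonal projection onto $\cP$.

\begin{definition}
A \emph{half-space solution} is a non-trivial $\gamma$-homogeneous solution of \eqref{top} in $\R^3$ whose trace on $\{z=0\}$ is supported in a closed half-plane. It is \emph{positive} if the trace is strictly positive in the interior of that half-plane.
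\end{definition}

The profile $U_\gamma$ is a positive half-space solution. The core of the paper is the following statement. It says that, near such a solution, the constraint can always be met at no cost in energy, whatever the values of the negative modes.

\begin{theorem}\label{thm:sign}
Let $w_0$ be the trace on $\T$ of a positive half-space solution. There is $\delta>0$ such that, for every $p\in\cP$ with $\|p-\Pi w_0\|_{L^2(\T)}\le\delta$, there exists $w\in H^{1/2}(\T)$ with
\begin{equation}\label{sign}
w\ge0,\qquad \Pi w=p,\qquad Q(w)\le0 .
\end{equation}
Moreover, if $\ell\ge3$, there exists $w\in H^{1/2}(\T)$ with $w\ge0$ and $Q(w)<0$.
\end{theorem}

The strict inequality produces the new frequencies. Let
\begin{equation}\label{mu}
\mu(\lambda):=\inf_{w\in\cC}Q_\lambda(w),\qquad \cC:=\Big\{w\in H^{1/2}(\T):\ w\ge0,\ \int_\T w=2\pi\Big\}.
\end{equation}

\begin{theorem}\label{thm:freq}
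Let $\ell\ge3$. The function $\mu$ has a smallest zero $\lambda_*$ in $(\ell,\ell+1)$. It satisfies $\lambda_*<\gamma$, and it is the smallest element of $\cA_3\cap(\ell,\ell+1)$.
\end{theorem}

The non-strict inequality produces an epiperimetric inequality for the Weiss energy
\[
\cW(\zeta):=\int_{B_1^+}|\nabla\zeta|^2-\gamma\int_S\zeta^2 .
\]
For $c\in H^1(S)$, we write $r^\gamma c$ for the $\gamma$-homogeneous extension of $c$.

\begin{theorem}\label{thm:epi}
There is $\kappa\in(0,1)$, depending only on $\ell$, with the following property. Let $u_0$ be a positive half-space solution, with trace $w_0$ on $\T$, and let $\delta$ be given by Theorem \ref{thm:sign}. Let $c\in H^1(S)$ have trace $w\ge0$, with $\|w-w_0\|_{L^2(\T)}\le\delta$. Then there exists $\zeta\in H^1(B_1^+)$ such that $\zeta=c$ on $S$, $\zeta\ge0$ on $\{z=0\}$, and
\[
\cW(\zeta)\le(1-\kappa)\,\cW(r^\gamma c).
\]
\end{theorem}

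\begin{theorem}\label{thm:rate}
Let $u$ solve \eqref{top} in $B_1\subset\R^3$, and suppose that one blow-up $u_0$ of $u$ at $0$ is a positive half-space solution. Then $u_0$ is the only blow-up at $0$. Moreover, for some $a,C>0$ and some $\alpha>0$ depending only on $\ell$,
\[
|u(X)-a\,u_0(X)|\le C|X|^{\gamma+\alpha}\qquad\text{in }B_{1/2}.
\]
\end{theorem}

Theorem \ref{thm:main} follows at once from Theorems \ref{thm:freq} and \ref{thm:rate}.

\begin{remark}
We do not compute $\lambda_*$, and we do not know whether a smaller frequency appears in $(\ell,\gamma)$ when $N\ge4$. Theorems \ref{thm:epi} and \ref{thm:rate} do not cover dimensions $N\ge4$, nor half-space solutions whose trace vanishes on a ray inside the half-plane.
\end{remark}

\subsection{Comparison with earlier results and with partially segregated maps}

We refer to \cite{FR,PSU} for the general theory of \eqref{top}. Homogeneous solutions of even and odd degree were classified in \cite{GP} and \cite{FRS}, respectively, and every integer is isolated in $\cA_N$ \cite{CSV,SY1}. Franceschini and Savin proved that the intervals $(2k,2k+1)$ contain no frequency \cite{FS1}. They also constructed, for each odd $\ell$, a solution in $\R^3$ with $\ell$-fold symmetry and frequency in $(\ell,\ell+1)$, and showed that this frequency is non-planar for large $\ell$ \cite{FS2}. The interval $(3,4)$ is of special interest, because it enters the study of generic regularity for the classical obstacle problem \cite{FRS,Kim}.

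Epiperimetric inequalities in the style of Weiss \cite{W} are known in every dimension at frequency $3/2$ \cite{FoS,GPS,CSV}, at odd frequencies \cite{CV}, and, in logarithmic form, at even frequencies \cite{CSV}. For the higher half-integers, they are proved in \cite{CSV} when $N=2$. In higher dimension, Franceschini and Serra \cite{FSe} showed that a solution differs from its blow-up by higher order terms at all free boundary points outside a set of dimension $N-3$.

The work closest to Theorem \ref{thm:rate} is that of Savin and Yu \cite{SY2}, on frequency $7/2$ in $\R^3$. They proved that half-space solutions form an isolated family, and that blow-ups in this family are unique. Their rate of convergence is logarithmic in general, and is a power under a nondegeneracy assumption which $U_{7/2}$ does not satisfy. Theorem \ref{thm:rate} gives a power rate at $U_{7/2}$, and applies to all the higher half-integers as well.

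Our construction resembles an idea of Soave and Terracini \cite[Section 8]{ST}, introduced for partially segregated harmonic maps. In that problem, naive interpolation near a singular point violates the constraint. They unfold the densities into a single sign-changing function on a covering, anti-invariant under a deck transformation. They modify this function near the singular point and then fold it back, and the constraint is recovered from the anti-invariance.

No result of \cite{ST} is used here, but our argument has a similar structure. We unfold the trace of a half-space profile into a trigonometric polynomial $A$ with $A(\theta+\pi)=-A(\theta)$. The folding map is a convolution of Abel type. The two singular points of the profile on the equator correspond to one antipodal pair of zeros of $A$. When the profile is degenerate, as $U_\gamma$ is for $\ell\ge3$, these zeros can split under perturbation. We then replace $A$ by its positive part near the zero, and fold back. Antiperiodicity makes the result nonnegative near \emph{both} singular points, and its energy can be computed exactly.

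Two ingredients are borrowed. Minimizing a quadratic form over a cone, as in \eqref{mu}, is the copositivity argument of linear complementarity theory \cite{CPS}. The radial interpolation in Section \ref{sec:epi} is in the spirit of the direct method of \cite{CSV}.

\subsection*{Structure of the paper}
In Section \ref{sec:eq} we diagonalize $Q_\lambda$ and describe homogeneous solutions through their traces. Section \ref{sec:unf} introduces the unfolding, and Section \ref{sec:comp} contains the proof of Theorem \ref{thm:sign}. Theorem \ref{thm:freq} is proved in Section \ref{sec:freq}, and Theorems \ref{thm:epi} and \ref{thm:rate} in Section \ref{sec:epi}.

\section{The energy on the equator}\label{sec:eq}

Throughout this section $\lambda\in(\ell,\ell+1)$. Since $\lambda(\lambda+1)$ stays away from the Dirichlet spectrum, the map $\lambda\mapsto E_\lambda$ is continuous in the norm of operators from $H^{1/2}(\T)$ to $H^1(S)$. Hence $\lambda\mapsto Q_\lambda$ is continuous in the norm of bilinear forms on $H^{1/2}(\T)$. By the definition of $E_\lambda$,
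\begin{equation}\label{anyext}
Q_\lambda(w,v)=\fa_\lambda(E_\lambda w,\psi)\qquad\text{for every $\psi\in H^1(S)$ with trace $v$.}
\end{equation}

\subsection{Fourier multipliers}

Let $\hat w_m:=\frac1{2\pi}\int_\T we^{-im\theta}\,d\theta$, and let
\[
\rho(y):=\sqrt2\,\frac{\Gamma\big(\frac{y+1}2\big)}{\Gamma\big(\frac y2\big)} .
\]
On $(0,\infty)$ the function $\rho$ is positive, increasing and strictly log-concave, because $\Gamma'/\Gamma$ is increasing and strictly concave. Moreover $\rho(y)\sim\sqrt y$ as $y\to+\infty$.

\begin{lemma}\label{lem:mult}
We have $Q_\lambda(w)=2\pi\sum_{m\in\Z}t_m(\lambda)|\hat w_m|^2$, where
\begin{equation}\label{tm}
t_m(\lambda)=\begin{cases}
\rho(\lambda+1+|m|)\,\rho(|m|-\lambda)&\text{if }|m|\ge\ell+1,\\[1mm]
-\tan\frac{\pi(\lambda-|m|)}2\ \rho(\lambda+1+|m|)\,\rho(\lambda+1-|m|)&\text{if }|m|\le\ell .
\end{cases}
\end{equation}
In particular:
\begin{itemize}
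\item[(i)] $Q_\lambda$ is negative definite on $\cP$, and $Q_\lambda(w)=Q_\lambda(\Pi w)+Q_\lambda(w-\Pi w)$.
\item[(ii)] If $\Pi w=0$, then $Q_\lambda(w)\ge c\|w\|_{H^{1/2}}^2$, with $c>0$ locally uniform in $\lambda$.
\item[(iii)] As $\lambda\to\ell^+$, we have $t_0(\lambda)\to+\infty$, and $t_m(\lambda)\to0$ for odd $m$ with $|m|\le\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $m\ge0$. By separation of variables, the extension of $e^{\pm im\theta}$ is $e^{\pm im\theta}P(z)/P(0)$, where $P=\mathsf P_\lambda^{-m}$ is the Ferrers function. The outer normal derivative on the equator is $-\pa_z$, so that $t_{\pm m}=-P'(0)/P(0)$. By \cite[14.5.1 and 14.5.2]{DLMF},
\[
P(0)=\frac{2^{-m}\sqrt\pi}{\Gamma\big(\frac{\lambda+m+2}2\big)\Gamma\big(\frac{m-\lambda+1}2\big)},\qquad
P'(0)=-\frac{2^{1-m}\sqrt\pi}{\Gamma\big(\frac{\lambda+m+1}2\big)\Gamma\big(\frac{m-\lambda}2\big)} .
\]
Thus $t_{\pm m}=\rho(\lambda+1+m)\rho(m-\lambda)$. The reflection formula for $\Gamma$ gives $\rho(-y)=-\tan(\pi y/2)\rho(1+y)$, and \eqref{tm} follows.

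For $|m|\le\ell$ odd, the tangent in \eqref{tm} is positive and tends to $0$ as $\lambda\to\ell^+$. For $|m|\le\ell$ even, it is negative and tends to $-\infty$. Finally, $t_m>0$ for $|m|\ge\ell+1$, and $t_m/|m|\to1$ as $|m|\to\infty$, locally uniformly in $\lambda$. This proves (i)--(iii).
\end{proof}

\subsection{Homogeneous solutions}

\begin{lemma}\label{lem:hom}
Let $c\in H^1(S)$ have trace $w$. The even extension of $u=r^\lambda c$ is a non-trivial solution of \eqref{top} if and only if $c=E_\lambda w$, $w\not\equiv0$, and
\begin{equation}\label{lcp}
w\ge0,\qquad Q_\lambda(w)=0,\qquad Q_\lambda(w,v)\ge0\ \text{ for every }v\in H^{1/2}(\T),\ v\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
For smooth $\varphi$ with compact support, an integration by parts in $r$ gives
\begin{equation}\label{slice}
\int_{\{z>0\}}\nabla u\cdot\nabla\varphi=\int_0^\infty r^\lambda\,\fa_\lambda\big(c,\varphi(r\,\cdot)\big)\,dr .
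\end{equation}
By density and Hardy's inequality, this holds for every compactly supported $\varphi\in H^1$.

Suppose that $u$ is a non-trivial solution, and fix $\xi\in C_c^\infty(0,\infty)$ with $0\le\xi\le1$ and $\xi\not\equiv0$. We test \eqref{vi} with $\varphi=\xi(r)\psi$. The choice $\psi\in H_0^1(S)$ gives $c=E_\lambda w$, and in particular $w\not\equiv0$. The choice $\psi=E_\lambda v$ with $v\ge0$ gives $Q_\lambda(w,v)\ge0$. Testing with $\varphi=-\xi(r)u$ gives $Q_\lambda(w)\le0$. Hence \eqref{lcp} holds.

Conversely, assume that $c=E_\lambda w$ and that \eqref{lcp} holds. Let $\varphi$ be admissible in \eqref{vi}, and let $v_r$ be the trace of $\varphi(r\,\cdot)$ on $\T$. For a.e. $r$ we have $v_r+r^\lambda w\ge0$. By \eqref{anyext},
\[
\fa_\lambda\big(c,\varphi(r\,\cdot)\big)=Q_\lambda(w,v_r)=Q_\lambda(w,v_r+r^\lambda w)\ge0,
\]
and \eqref{vi} follows from \eqref{slice}.
\end{proof}

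\section{Unfolding of half-space profiles}\label{sec:unf}

In this section and in the next one, $\lambda=\gamma$. Let $T$ be the operator on $\T$ with multipliers $t_m(\gamma)$, so that $Q(w,v)=\langle Tw,v\rangle$. It commutes with translations and derivatives. We identify a compactly supported function on $\R$ with its $2\pi$-periodization, while the elements of $\cP$ are regarded as periodic functions on $\R$. All convolutions are taken on $\R$.

The trace of $U_\gamma$ on $\T$ is $h:=(\sin\theta)^\gamma\one_{[0,\pi]}$, and $U_\gamma|_S=Eh$. Computing $-\pa_zU_\gamma$ on the equator, we find
\begin{equation}\label{Th}
Th=\gamma\,|\sin\theta|^{\gamma-1}\one_{[\pi,2\pi]} .
\end{equation}
We introduce
\[
L:=\prod_{j=1,3,\dots,\ell}\big(\pa_\theta^2+j^2\big),\qquad Z:=c_\gamma\,Lh,\qquad c_\gamma:=\frac{\sqrt\pi}{\Gamma(\gamma+1)} .
\]
The operator $L$ has order $\ell+1$, and its kernel is $\cP$. Since $\gamma=\ell+1/2$, we have $h\in W^{\ell+1,1}(\R)$. Thus $Z$ is an integrable function, supported in $[0,\pi]$ and smooth in $(0,\pi)$. It satisfies
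\begin{equation}\label{Zprop}
Z(\pi-\theta)=Z(\theta),\qquad Z(\theta)=\theta^{-1/2}\big(1+O(\theta^2)\big)\ \text{ as }\theta\to0^+ .
\end{equation}
Moreover,
\begin{equation}\label{Zkill}
A*Z=c_\gamma(LA)*h=0\quad\text{for every }A\in\cP,\qquad\text{that is,}\quad\Pi Z=0 .
\end{equation}
For $A\in\cP$ and $\beta\in\R$, the \emph{folding of $A$ at $\beta$} is
\[
V_\beta[A]:=\big(A\one_{(\beta,\infty)}\big)*Z .
\]
By \eqref{Zkill}, this function is supported in $[\beta,\beta+\pi]$. On that interval it has the two expressions
\begin{equation}\label{two}
V_\beta[A](\theta)=\int_\beta^\theta A(\tau)Z(\theta-\tau)\,d\tau=-\int_{\theta-\pi}^\beta A(\tau)Z(\theta-\tau)\,d\tau .
\end{equation}
If $A(\tau)\sim a(\tau-\beta)^j$ as $\tau\to\beta$, with $a\ne0$, then \eqref{Zprop} and \eqref{two} give
\begin{equation}\label{order}
V_\beta[A](\theta)\sim a'(\theta-\beta)^{j+1/2}\quad\text{as }\theta\to\beta^+,\qquad\text{with }a'/a>0 .
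\end{equation}

\begin{lemma}\label{lem:fold}
Let $\cK_\beta:=\operatorname{span}\{h^{(j)}(\cdot-\beta):\ 0\le j\le\ell\}$.
\begin{itemize}
\item[(i)] The map $A\mapsto V_\beta[A]$ is an isomorphism from $\cP$ onto $\cK_\beta$.
\item[(ii)] Every $V\in\cK_\beta$ is continuous and belongs to $H^{1/2}(\T)$. Moreover $Q(V,v)=0$ for every continuous $v\in H^{1/2}(\T)$ supported in $[\beta,\beta+\pi]$. In particular, $Q(V)=0$.
\item[(iii)] The projection $JA:=\Pi V_\beta[A]$ does not depend on $\beta$, and $J:\cP\to\cP$ is an isomorphism.
\item[(iv)] If the trace $w_0$ of a half-space solution is supported in $[0,\pi]$, then $w_0=V_0[A_0]$ for a unique $A_0\in\cP$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Since $LA=0$, the distribution $L(A\one_{(\beta,\infty)})$ is a combination of the derivatives of order at most $\ell$ of the Dirac mass at $\beta$. Hence
\[
V_\beta[A]=c_\gamma\,L(A\one_{(\beta,\infty)})*h\in\cK_\beta .
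\]
The map is injective by \eqref{order}, and it is onto because $\dim\cK_\beta\le\ell+1=\dim\cP$.

(ii) For $j\le\ell$, the function $h^{(j)}$ vanishes at $0$ and $\pi$ at order $\gamma-j\ge1/2$. It belongs to $W^{1,3/2}(\T)$, which embeds in $H^{1/2}(\T)\cap C(\T)$. The right hand side of \eqref{Th} belongs to $W^{\ell,1}(\T)$. Therefore $TV$ is an integrable function, which vanishes a.e. in $(\beta,\beta+\pi)$. Mollifying $v$, we obtain $Q(V,v)=\int_\T v\,TV=0$.

(iii) For $\beta<\beta'$ we have
\begin{equation}\label{diff}
V_\beta[A]-V_{\beta'}[A]=\big(A\one_{(\beta,\beta')}\big)*Z,
\end{equation}
and this has zero projection by \eqref{Zkill}. If $JA=0$, then $V_0[A]$ has zero projection and, by (ii), zero energy. It vanishes by Lemma \ref{lem:mult}(ii), and so $A=0$.

(iv) Solutions are continuous, and $Q(w_0)=0$ by Lemma \ref{lem:hom}. Let $A_0:=J^{-1}\Pi w_0$ and $V:=V_0[A_0]$. By (ii),
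\[
Q(w_0-V)=Q(w_0)-2Q(V,w_0)+Q(V)=0 .
\]
Since $\Pi(w_0-V)=0$, Lemma \ref{lem:mult}(ii) gives $w_0=V$. Uniqueness follows from (i).
\end{proof}

The next lemma is where the sign in Theorem \ref{thm:sign} comes from.

\begin{lemma}\label{lem:kernel}
There exist $\eta_0\in(0,\pi/4)$ and a continuous function $k$ on $[-2\eta_0,2\eta_0]$ such that:
\begin{itemize}
\item[(i)] $Z>0$ in $(0,2\eta_0]\cup[\pi-2\eta_0,\pi)$, and $k(\theta)<0$ for $\theta\ne0$;
\item[(ii)] if $A\in\cP$ and $I,I'\subset[-\eta_0,\eta_0]$ are disjoint open intervals, then
\[
Q\big((A\one_I)*Z,\ (A\one_{I'})*Z\big)=\int_I\int_{I'}k(\tau-\tau')A(\tau)A(\tau')\,d\tau'\,d\tau .
\]
\end{itemize}
\end{lemma}

\begin{proof}
The statement on $Z$ holds for small $\eta_0$, by \eqref{Zprop}. Let $\Phi(\theta):=Q(h,h(\cdot-\theta))$. This function is even, and by \eqref{Th}
\[
\Phi(\theta)=\gamma\int_0^\theta\sin^{\gamma-1}\tau\ \sin^\gamma(\theta-\tau)\,d\tau\qquad\text{for }0\le\theta\le\pi .
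\]
Let $n:=2\gamma=2\ell+1$, which is an odd integer. Substituting $\tau=\theta y$ and expanding the sines, we find
\[
\Phi(\theta)=\gamma|\theta|^n\int_0^1y^{\gamma-1}(1-y)^\gamma\Big(1-\frac{\theta^2}6\big((\gamma-1)y^2+\gamma(1-y)^2\big)+O(\theta^4)\Big)\,dy .
\]
The weight $\gamma y^{\gamma-1}(1-y)^\gamma$ has total mass $\Gamma(\gamma+1)^2/n!$. The means of $y^2$ and $(1-y)^2$ with respect to it are $\gamma/(4\gamma+2)$ and $(\gamma+2)/(4\gamma+2)$. Hence
\begin{equation}\label{Phi}
c_\gamma^2\,\Phi(\theta)=\frac{\pi}{n!}\,|\theta|^n\Big(1-\frac\gamma{12}\theta^2+O(\theta^4)\Big),
\end{equation}
where the last factor is even and analytic near $0$.

We now apply $L^2$. It contains only derivatives of even order, and
\[
L^2=\pa_\theta^{n+1}+2\Sigma\,\pa_\theta^{n-1}+\cdots,\qquad \Sigma:=1^2+3^2+\dots+\ell^2=\frac{\ell(\ell+1)(\ell+2)}6 .
\]
In the sense of distributions,
\[
\pa_\theta^{n+1}|\theta|^n=2\,n!\,\delta_0,\qquad\pa_\theta^{n-1}|\theta|^n=n!\,|\theta|,\qquad\pa_\theta^{n+1}|\theta|^{n+2}=(n+2)!\,|\theta| .
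\]
All the other terms arising from \eqref{Phi} are $O(|\theta|^3)$. Furthermore,
\[
2\Sigma-\frac{\gamma(n+1)(n+2)}{12}=\frac{\ell+1}{12}\Big(4\ell(\ell+2)-(2\ell+1)(2\ell+3)\Big)=-\frac{\ell+1}4 .
\]
Therefore, in a neighborhood of $0$,
\begin{equation}\label{k}
c_\gamma^2L^2\Phi=2\pi\delta_0+k,\qquad k(\theta)=-\frac{\pi(\ell+1)}4|\theta|+O(|\theta|^3),
\end{equation}
with $k$ continuous. We choose $\eta_0$ so small that this neighborhood contains $[-3\eta_0,3\eta_0]$ and that (i) holds.

Let $f,g$ be smooth and supported in $[-3\eta_0/2,3\eta_0/2]$. Since $f*Z=c_\gamma(Lf)*h$, we have
\begin{align*}
Q(f*Z,g*Z)&=c_\gamma^2\iint\Phi(\tau-\tau')\,Lf(\tau)\,Lg(\tau')\,d\tau\,d\tau'\\
&=2\pi\int fg+\iint k(\tau-\tau')f(\tau)g(\tau')\,d\tau\,d\tau' .
\end{align*}
We apply this to mollifications of $A\one_I$ and $A\one_{I'}$. The functions $(A\one_I)*Z$ and $(A\one_{I'})*Z$ belong to $H^{1/2}(\T)$, by \eqref{diff} and Lemma \ref{lem:fold}(ii), so we can pass to the limit. The term $\int fg$ tends to $0$ because $I\cap I'=\emptyset$, and (ii) follows.
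\end{proof}

\section{Construction of the competitors}\label{sec:comp}

In this section we prove Theorem \ref{thm:sign}. Let $0<\eta\le\eta_0$, and let $A\in\cP$ satisfy
\begin{equation}\label{ends}
A(-\eta)<0<A(\eta).
\end{equation}
Then $A$ changes sign at an odd number of points $\beta_1<\dots<\beta_{2q+1}$ of $(-\eta,\eta)$. We write $V_i:=V_{\beta_i}[A]$, and we define
\begin{equation}\label{comp}
w_A:=V_1-V_2+V_3-\dots+V_{2q+1}=(A\chi)*Z,\qquad\chi:=\sum_{i=1}^{2q+1}(-1)^{i+1}\one_{(\beta_i,\infty)} .
\end{equation}
We have $\chi=0$ on $(-\infty,-\eta]$ and $\chi=1$ on $[\eta,\infty)$. Writing $A=A^+-A^-$ with $A^\pm\ge0$,
\begin{equation}\label{parts}
A\chi=A^+\quad\text{and}\quad-A(1-\chi)=A^-\qquad\text{on }[-\eta,\eta].
\end{equation}
The function $w_A$ is supported in $[-\eta,\pi+\eta]$, an interval of length less than $2\pi$. Since the signs in \eqref{comp} add up to $1$, Lemma \ref{lem:fold}(iii) gives
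\begin{equation}\label{proj}
\Pi w_A=JA .
\end{equation}

\begin{lemma}\label{lem:pos}
We have $w_A\ge0$ on $[-\eta,\eta]\cup[\pi-\eta,\pi+\eta]$.
\end{lemma}

\begin{proof}
If $\theta\in[-\eta,\eta]$, then by \eqref{parts}
\[
w_A(\theta)=\int_{-\eta}^\theta A^+(\tau)Z(\theta-\tau)\,d\tau,
\]
and here $0<\theta-\tau\le2\eta_0$. If $\theta\in[\pi-\eta,\pi+\eta]$, we use \eqref{Zkill} to write $w_A=-(A(1-\chi))*Z$. This gives
\[
w_A(\theta)=\int_{\theta-\pi}^\eta A^-(\tau)Z(\theta-\tau)\,d\tau,
\]
and here $\pi-2\eta_0\le\theta-\tau<\pi$. In both cases the integrand is nonnegative, by Lemma \ref{lem:kernel}(i).
\end{proof}

\begin{lemma}\label{lem:energy}
We have $Q(w_A)=0$ if $q=0$, and $Q(w_A)<0$ if $q\ge1$.
\end{lemma}

\begin{proof}
Let $\nu_i:=(-1)^{i+1}$. For $1\le a\le2q$, let $I_a:=(\beta_a,\beta_{a+1})$ and
\[
D_a:=V_a-V_{a+1}=(A\one_{I_a})*Z .
\]
Since $Q(V_i)=0$ for every $i$, we have $2Q(V_i,V_j)=-Q(V_i-V_j)$. Hence
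\[
Q(w_A)=-\sum_{i<j}\nu_i\nu_j\,Q(V_i-V_j)=-\sum_{i<j}\nu_i\nu_j\sum_{i\le a,b<j}Q(D_a,D_b).
\]
For $a\le b$, the sum of $\nu_i\nu_j$ over $i\le a$ and $j>b$ equals $s_a(1-s_b)$, where $s_a:=\nu_1+\dots+\nu_a$. Now $s_a=1$ for $a$ odd and $s_a=0$ for $a$ even. Thus the diagonal terms cancel, and
\[
Q(w_A)=-2\sum_{\substack{a<b\\ a\text{ odd},\ b\text{ even}}}Q(D_a,D_b).
\]
Apart from finitely many zeros, $A>0$ on $I_a$ for $a$ odd, and $A<0$ on $I_b$ for $b$ even. Since $k<0$, Lemma \ref{lem:kernel} shows that each term $Q(D_a,D_b)$ in the last sum is strictly positive. The sum is empty exactly when $q=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sign}]
After a rotation, $w_0$ is supported in $[0,\pi]$ and positive in $(0,\pi)$. By Lemma \ref{lem:fold}(iv), $w_0=V_0[A_0]$ with $A_0\in\cP\setminus\{0\}$. We fix $\eta\in(0,\eta_0]$ such that $A_0$ has no zero in $[-\eta,\eta]\setminus\{0\}$.

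The first expression in \eqref{two}, with $\theta$ near $0$, shows that $A_0>0$ in $(0,\eta]$. The second one, with $\theta$ near $\pi$, shows that $A_0<0$ in $[-\eta,0)$. Let $A\in\cP$ satisfy
\begin{equation}\label{close}
\|A-A_0\|_{L^\infty}<\min\Big\{A_0(\eta),\ |A_0(-\eta)|,\ \|Z\|_{L^1}^{-1}\min_{[\eta,\pi-\eta]}w_0\Big\}.
\end{equation}
Then \eqref{ends} holds, and
\[
w_A-w_0=\big(A\chi-A_0\one_{(0,\infty)}\big)*Z .
\]
The function in parentheses equals $0$ on $(-\infty,-\eta)$, $A^+-A_0^+$ on $[-\eta,\eta]$, and $A-A_0$ on $(\eta,\infty)$. It is therefore bounded by $\|A-A_0\|_{L^\infty}$, and \eqref{close} gives $w_A>0$ on $[\eta,\pi-\eta]$. Together with Lemma \ref{lem:pos}, this shows that $w_A\ge0$ on $\T$. Moreover, $\Pi w_A=JA$ by \eqref{proj}, and $Q(w_A)\le0$ by Lemma \ref{lem:energy}.

Since $JA_0=\Pi w_0$, the polynomial $A=J^{-1}p$ satisfies \eqref{close} whenever $p$ is close enough to $\Pi w_0$. This proves \eqref{sign}.

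Now let $\ell\ge3$, and take $w_0=h$. By \eqref{order}, $A_0$ vanishes at $0$ at order exactly $\ell$. The solutions of $LA=0$ vanishing at order at least $\ell$ form a line, which contains $\sin^\ell\theta$. Hence $A_0=a\sin^\ell\theta$ with $a>0$. For small $t>0$, the polynomial
\[
A=a\sin^{\ell-2}\theta\,\big(\sin^2\theta-t^2\big)\in\cP
\]
satisfies \eqref{close} and changes sign three times in $(-\eta,\eta)$. Thus $w_A\ge0$ and, by Lemma \ref{lem:energy}, $Q(w_A)<0$.
\end{proof}

\begin{remark}
For $\ell=3$, the last assertion of Theorem \ref{thm:sign} can be checked independently by hand. The function
\[
V:=(\sin\theta)^{3/2}(\sin\theta-\cos\theta)^2\,\one_{[0,\pi]}=\frac4{35}\Big(h''+\frac{49}4h\Big)-\frac47h'
\]
is nonnegative and belongs to $\cK_0$, so that $Q(V)=0$. By \eqref{Th}, on $(\pi,2\pi)$ we have
\[
TV=|\sin\theta|^{1/2}\Big(\frac32+\frac{12}5\sin^2\theta+5|\sin\theta|\cos\theta\Big).
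\]
The last factor equals $-9/250$ at the point where $\sin\theta=-3/5$ and $\cos\theta=-4/5$. Let $v\ge0$ be a smooth bump supported near this point. Then $Q(V+tv)=2t\int v\,TV+t^2Q(v)<0$ for small $t>0$.
\end{remark}

\section{Frequencies below the half-integers}\label{sec:freq}

Recall the function $\mu$ and the set $\cC$ defined in \eqref{mu}.

\begin{lemma}\label{lem:mu}
For every $\lambda\in(\ell,\ell+1)$ the infimum $\mu(\lambda)$ is attained. The function $\mu$ is continuous, and $\mu(\lambda)\to+\infty$ as $\lambda\to\ell^+$.
\end{lemma}

\begin{proof}
If $w\in\cC$, then $|\hat w_m|\le\hat w_0=1$ for every $m$. By Lemma \ref{lem:mult}, locally uniformly in $\lambda$,
\[
Q_\lambda(w)\ge c\|w\|_{H^{1/2}}^2-C\qquad\text{for every }w\in\cC .
\]
The set $\cC$ is weakly closed. The form $Q_\lambda$ is weakly lower semicontinuous, since its negative part has finite rank. Hence minimizers exist. As $\mu(\lambda)\le Q_\lambda(1)$, they are bounded in $H^{1/2}(\T)$ locally uniformly in $\lambda$. The continuity of $\mu$ now follows from the norm continuity of $\lambda\mapsto Q_\lambda$. Finally,
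\[
\mu(\lambda)\ge2\pi\Big(t_0(\lambda)+\sum_{m\text{ odd},\ |m|\le\ell}t_m(\lambda)\Big),
\]
and the right hand side tends to $+\infty$ as $\lambda\to\ell^+$, by Lemma \ref{lem:mult}(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:freq}]
By Theorem \ref{thm:sign}, $\mu(\gamma)<0$. By Lemma \ref{lem:mu}, $\mu$ has a smallest zero $\lambda_*\in(\ell,\gamma)$, and $\mu>0$ in $(\ell,\lambda_*)$.

Let $w\in\cC$ be a minimizer for $\mu(\lambda_*)$. Then $Q_{\lambda_*}(w)=0$, and by homogeneity $Q_{\lambda_*}\ge0$ on all nonnegative functions. For $v\ge0$ and $t>0$ we get
\[
0\le Q_{\lambda_*}(w+tv)=2tQ_{\lambda_*}(w,v)+t^2Q_{\lambda_*}(v),
\]
so that $Q_{\lambda_*}(w,v)\ge0$. Thus $w$ satisfies \eqref{lcp}, and $\lambda_*\in\cA_3$ by Lemma \ref{lem:hom}.

Conversely, let $\lambda\in\cA_3\cap(\ell,\ell+1)$. By Lemma \ref{lem:hom}, there is a non-trivial $w\ge0$ with $Q_\lambda(w)=0$. Hence $\mu(\lambda)\le0$, and so $\lambda\ge\lambda_*$.
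\end{proof}

\begin{remark}\label{rem:sym}
For $\ell\ge3$, no solution with frequency $\lambda\in(\ell,\gamma]$ is invariant under the rotation of angle $2\pi/\ell$. In particular, the solutions just found differ from those of \cite{FS2}.

Indeed, let $w\ge0$ be non-trivial and invariant under this rotation. Only the modes $m\in\ell\Z$ occur, and the only negative multiplier among them is $t_{\pm\ell}$. By \eqref{tm} and the strict log-concavity of $\rho$,
\[
|t_\ell|\le\rho(\lambda+1+\ell)\,\rho(\lambda+1-\ell)<\rho(\lambda+1)^2\le t_0 .
\]
Also $t_m>|t_\ell|$ for $|m|\ge2\ell$, because $\rho$ is increasing and $2\ell-\lambda>\lambda+1-\ell$. On the other hand, $\int_\T w(\theta)w(\theta+\pi)\,d\theta\ge0$ gives
\[
\sum_{m\text{ odd}}|\hat w_m|^2\le\sum_{m\text{ even}}|\hat w_m|^2 .
\]
It follows that $Q_\lambda(w)>0$, which is incompatible with \eqref{lcp}.
\end{remark}

\section{Epiperimetric inequality and rate of convergence}\label{sec:epi}

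Let $\sigma:=2\gamma+1$. In this section $\|\cdot\|$ denotes the norm of $L^2(S)$.

\subsection{Proof of Theorem \ref{thm:epi}}

If $\zeta=r^\gamma\psi(r,\cdot)$, an integration by parts in $r$ gives
\begin{equation}\label{Wslice}
\cW(\zeta)=\int_0^1r^{2\gamma}\Big(\fa\big(\psi(r,\cdot)\big)+\|r\pa_r\psi(r,\cdot)\|^2\Big)\,dr .
\end{equation}
In particular, $\cW(r^\gamma c)=\fa(c)/\sigma$.

\begin{proof}[Proof of Theorem \ref{thm:epi}]
We split
\[
c=Ew+d_-+d_+,\qquad d_\pm\in H_0^1(S),
\]
where $d_-$ is the projection of $c-Ew$ on the Dirichlet eigenfunctions with eigenvalue at most $\ell(\ell+1)$. Since $\ell<\gamma<\ell+1$, we have $\fa(d_-)\le0$ and $\fa(d_+)\ge c_1\|d_+\|^2$, with $c_1>0$ depending only on $\ell$.

Since $\|\Pi w-\Pi w_0\|_{L^2(\T)}\le\delta$, Theorem \ref{thm:sign} provides $\bar w\ge0$ with $\Pi\bar w=\Pi w$ and $Q(\bar w)\le0$. Let
\[
\bar c:=E\bar w+d_-,\qquad v:=c-\bar c=E(w-\bar w)+d_+ .
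\]
The range of $E$ is $\fa$-orthogonal to $H_0^1(S)$. Therefore
\[
\fa(\bar c)=Q(\bar w)+\fa(d_-)\le0,\qquad\fa(v)=Q(w-\bar w)+\fa(d_+).
\]
As $\Pi(w-\bar w)=0$, Lemma \ref{lem:mult}(ii) gives $\|v\|^2\le C_0\,\fa(v)$, with $C_0$ depending only on $\ell$. We fix $\eps>0$ such that $C_0\,\eps(\sigma+\eps)\le1$, and we define
\[
\zeta:=r^\gamma(\bar c+r^\eps v).
\]
Then $\zeta=c$ on $S$. The trace of $\zeta$ on $\{z=0\}$ is $r^\gamma\big((1-r^\eps)\bar w+r^\eps w\big)$, which is nonnegative. For $t\in[0,1]$,
\[
\fa(\bar c+tv)=(1-t)\fa(\bar c)+t\,\fa(c)-t(1-t)\fa(v)\le t\,\fa(c)-t(1-t)\fa(v).
\]
Inserting this in \eqref{Wslice} with $t=r^\eps$, we obtain
\begin{equation}\label{epi}
\cW(\zeta)\le\frac{\fa(c)}{\sigma+\eps}-\frac{\eps}{\sigma+2\eps}\Big(\frac{\fa(v)}{\sigma+\eps}-\eps\|v\|^2\Big)\le\frac{\fa(c)}{\sigma+\eps}.
\end{equation}
This is the desired inequality, with $\kappa=\eps/(\sigma+\eps)$.
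\end{proof}

\subsection{Proof of Theorem \ref{thm:rate}}

We use three classical facts about solutions of \eqref{top}; see \cite{AC,ACS} and \cite[Chapter 9]{PSU}.
\begin{itemize}
\item[(F1)] If $v$ is a solution in $B_2$, then $\|v\|_{C^{1,1/2}(\overline{B_1^+})}\le C\|v\|_{L^2(B_2^+)}$.
\item[(F2)] If $u\not\equiv0$, the function
\[
\cN(r):=\|u(r\,\cdot)\|^{-2}\int_{B_1^+}\big|\nabla\big(u(r\,\cdot)\big)\big|^2
\]
is nondecreasing, and $r\frac d{dr}\log\|u(r\,\cdot)\|=\cN(r)$.
\item[(F3)] The blow-ups at $0$ are the limits of $u(r_j\,\cdot)/\|u(r_j\,\cdot)\|$ along sequences $r_j\to0^+$. The convergence is locally uniform, and the blow-ups are homogeneous of degree $\cN(0^+)$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Let $r_j\to0^+$ be a sequence producing $u_0$, so that $\|u_0\|=1$ and $\cN(0^+)=\gamma$. For a large $j$, to be fixed later, we set
\[
v:=\frac{u(r_j\,\cdot)}{\|u(r_j\,\cdot)\|},\qquad v_r:=r^{-\gamma}v(r\,\cdot),\qquad\omega(r):=\cW(v_r).
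\]
By (F2),
\[
\omega(r)=\|v_r\|^2\big(\cN(r_jr)-\gamma\big)\ge0 .
\]
In particular, $\omega(1)\to0$ as $j\to\infty$.

\smallskip
\emph{Step 1) Uniform bounds.} By (F2), $r\mapsto\|v_r\|$ is nondecreasing, and by (F3) we have $\|v_2\|\le2$ for large $j$. Then (F1) bounds the functions $v_r$, $0<r\le1$, in $C^{0,1}(\overline S)$, uniformly in $r$ and $j$. Since $S$ has dimension two, any family bounded in $C^{0,1}(\overline S)$ satisfies
\begin{equation}\label{interp}
\|f\|_{L^\infty(S)}\le C\|f\|^{1/2}.
\end{equation}
Hence there is $\delta'\in(0,1)$, independent of $j$, such that $\|v_r-u_0\|\le\delta'$ implies $\|v_r-w_0\|_{L^2(\T)}\le\delta$. Here $w_0$ and $\delta$ are as in Theorem \ref{thm:epi}.

\smallskip
\emph{Step 2) Decay.} Differentiating in $r$, we find
\[
r\,\omega'(r)=\fa(v_r|_S)-\sigma\,\omega(r)+\|r\pa_rv_r\|^2 .
\]
Suppose that $\|v_r-u_0\|\le\delta'$ for all $r\in(r_0,1]$. By \eqref{vi}, $v_r$ minimizes $\cW$ among the functions which agree with it on $S$ and are nonnegative on $\{z=0\}$. Thus \eqref{epi} gives $\fa(v_r|_S)\ge(\sigma+\eps)\omega(r)$, and so
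\[
r\,\omega'(r)\ge\eps\,\omega(r)+\|r\pa_rv_r\|^2\qquad\text{in }(r_0,1].
\]
It follows that $\omega(r)\le r^\eps\omega(1)$. Moreover, if $r_0<r'\le r\le1$ and $r'\ge r/2$, the Cauchy--Schwarz inequality gives
\[
\|v_r-v_{r'}\|^2\le\log2\int_{r'}^r\|t\,\pa_tv_t\|^2\,\frac{dt}t\le\omega(r).
\]
Summing over dyadic scales, we obtain
\begin{equation}\label{cauchy}
\|v_r-v_{r'}\|\le C_1\,\omega(1)^{1/2}\,r^{\eps/2}\qquad\text{for }r_0<r'\le r\le1,
\end{equation}
with $C_1$ depending only on $\eps$.

\smallskip
\emph{Step 3) Conclusion.} We fix $j$ so large that $\|v_1-u_0\|+C_1\omega(1)^{1/2}\le\delta'/2$. Let $r_0<1$ be the smallest number for which the assumption of Step 2 holds. By \eqref{cauchy}, $\|v_r-u_0\|\le\delta'/2$ in $(r_0,1]$. By continuity, this forces $r_0=0$.

Hence $v_r|_S$ converges in $L^2(S)$, as $r\to0^+$, to some $c_\infty$ with $\|c_\infty-u_0\|\le\delta'/2$. In particular $c_\infty\not\equiv0$. By \eqref{cauchy} and \eqref{interp},
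\[
\|v_r-c_\infty\|_{L^\infty(S)}\le Cr^{\eps/4}.
\]
Consequently $u(r\,\cdot)/\|u(r\,\cdot)\|\to c_\infty/\|c_\infty\|$ on $S$ as $r\to0^+$. So the blow-up is unique, and $c_\infty$ is a positive multiple of $u_0$. Scaling back, we obtain the stated estimate in $B_{r_j}$ with $\alpha=\eps/4$. It extends to $B_{1/2}$ after enlarging $C$.
\end{proof}

\end{document}
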